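# The Anderson transition for power-law hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the infinite power-law random band matrix, whose entries have size $|x-y|^{-\alpha}$, has a metal–insulator transition exactly at $\alpha=1$. At every bandwidth and every disorder strength, its spectrum is pure point for $\alpha>1$, purely continuous for $\alpha=1$, and purely absolutely continuous for $1/2<\alpha<1$. The delocalization results hold in every dimension. The localization result also covers deterministic hopping $|x-y|^{-r}$ for all $r>1$, and the one-dimensional fractional Anderson model.

## 1. Introduction

Novikov and Schwarz [NS] attached a conserved 2-form, the symplectic Wronskian, to a discrete Lagrangian system. For linear systems this form underlies scattering theory. They asked which power of decay a nonlocal interaction needs for the form to behave well on solutions. On the line they suggested the power $3+\epsilon$.

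For the Lagrangian $\frac12\langle\psi,(H-E)\psi\rangle$ on $\mathbb Z$, the coefficient of the edge $(c-1,c)$ in their form is, up to normalization,
$$\Omega_c(u,v)=\sum_{x<c\le y}H_{xy}(u_xv_y-v_xu_y).$$
If the $H_{xy}$ are independent and centered, of size $|x-y|^{-\alpha}$, this sum has finite variance for all fixed bounded $u,v$ exactly when $\alpha>1$. Solutions depend on $H$, so this observation does not apply to them. We show that for $\alpha>1$ the form can nevertheless be controlled on Green functions (Lemma 4). We also show that $\alpha=1$ is the exact threshold for scattering states in a disordered chain.

### Setting and results

Throughout, $H=(H_{xy})_{x,y\in\mathbb Z^d}$ is real symmetric. Its entries are independent up to symmetry, and the law of $H_{xy}$ depends only on $x-y$. Put $V_x=H_{xx}$ and, for $n\neq0$,
$$a(n)=\mathbb EH_{0n},\qquad s(n)^2=\operatorname{Var}H_{0n}.$$
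We assume $\sum_{n\ne0}(a(n)^2+s(n)^2)<\infty$. Then $H$ is almost surely essentially self-adjoint (Lemma 1).

**Main Theorem.** *Let $d=1$. Let the off-diagonal entries be centered Gaussians with $c|n|^{-\alpha}\le s(n)\le C|n|^{-\alpha}$, where $c>0$ and $\alpha>1/2$. Let $V_0$ have a bounded density. Almost surely, the spectrum of $H$ is*

- *pure point if $\alpha>1$;*
- *purely continuous if $\alpha=1$;*
- *purely absolutely continuous if $\alpha<1$.*

This follows from three more general theorems. The first uses a condition on the mean hopping.

**(M)** There are $\beta>1/2$ and vectors $p_i,q_i$ in a Hilbert space $\mathcal K$ such that $a(i+j-1)=\langle p_i,q_j\rangle$ and $\|p_i\|+\|q_i\|\le Ci^{-\beta}$ for all $i,j\ge1$.

**Theorem A.** *Let $d=1$. Assume (M), assume $s(n)\le C|n|^{-\alpha}$ for some $\alpha>1$, and let $V_0$ be nonconstant. Almost surely, $\delta_x\in\operatorname{Ran}(H-E)$ for all $x$ and Lebesgue-almost every $E$, and $H$ has no absolutely continuous spectrum. If the law of $V_0$ is absolutely continuous, the spectrum is almost surely pure point.*

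**Theorem B.** *Let $d\ge1$. Let the off-diagonal entries be Gaussian with $s(n)\ge c|n|^{-\alpha}$ for some $\alpha<d$. For every law of $V_0$, the spectrum is almost surely purely absolutely continuous.*

**Theorem C.** *Let $d\ge1$. Let the off-diagonal entries have atomless laws, with $s(n)\ge c|n|^{-d}$ and $\mathbb E(H_{0n}-a(n))^4\le Cs(n)^4$. If $V_0$ has a bounded density, then almost surely $H$ has no eigenvalues.*

Theorem A allows deterministic hopping, $s=0$. Condition (M) is preserved under sums and holds in the following cases.

1. **Any kernel with $|a(n)|\le Cn^{-r}$, $r>3/2$.** Take $\beta=r/2-1/4$. The part $j\ge i$ of the matrix $a(i+j-1)$ is represented by $q_j=j^{-\beta}e_j$ and $p_i=\sum_{j\ge i}j^\beta a(i+j-1)e_j$. The part $j<i$ is treated symmetrically.
2. **Moment sequences $a(n)=\pm\int_0^1t^n\,dm(t)=O(n^{-r})$, with $m\ge0$ and $r>1$.** Take $q_i=\pm p_i=t^{i-1/2}\in L^2(m)$. This includes $a(n)=n^{-r}$ for every $r>1$. It also includes $(-\Delta)^\nu$ for every $0<\nu<1$, whose kernel is a multiple of $\int_0^1t^{n-\nu-1}(1-t)^{2\nu}dt$.

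### Previous results

The threshold $\alpha=d$ goes back to resonance counting by Anderson [A] and Levitov [L]. Mirlin, Fyodorov, Dittes, Quezada and Seligman [MFDQS] introduced power-law random band matrices in 1996 and predicted the transition at $\alpha=1$.

*Localization.* Aizenman and Molchanov [AM] proved localization for decay exponent $r>d$ at large disorder. At arbitrary disorder in one dimension, Jakšić and Molchanov [JM], building on Simon and Spencer [SS], obtained pure point spectrum for $r>8$ under conditions on the symbol.

The best previous result is due to Jiang and Shi [JS1]. They prove pure point spectrum, with eigenfunction decay, for the kernel $|n|^{-r}$ with $r>3/2$ and a uniformly distributed potential. Ammari and Qiu [AQ] exclude absolutely continuous spectrum for certain regular, barely summable kernels with multiplicative disorder.

For $1<r<3/2$, extended band-edge states have been predicted at weak disorder [R]. Theorem A shows that they produce no continuous spectrum.

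*Delocalization.* Fan, Yang and Yin [FYY] prove lower bounds on localization lengths for finite power-law band matrices of large bandwidth. For a hierarchical analogue, von Soosten and Warzel [vSW] prove Hölder continuity of spectral measures in part of the delocalized range. I know of no earlier proof of absolutely continuous spectrum for power-law random band matrices. The recent preprints [O] concern nearest-neighbour models and are not used here.

*The critical exponent.* Jiang and Shi [JS2] conjecture that pure point spectrum can fail at arbitrarily large disorder, for a potential with bounded density and some deterministic $T$ with $|T_{xy}|\le C|x-y|^{-d}$. Theorem C proves this. Take $T_{xy}=\xi_{xy}|x-y|^{-d}$ with $\xi_{xy}$ uniform on $[-1,1]$. By Fubini, for almost every such $T$ and every rational $\lambda>0$, the operator $V+\lambda T$ almost surely has no eigenvalues.

*What is not proved.* We do not prove that the critical spectrum is singular, and we do not prove dynamical localization. The nonlinear and tree versions of the question in [NS] are not treated.

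## 2. Preliminaries

We write $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ for the operator, Hilbert–Schmidt and trace norms. Lebesgue measure is $|S|$, and $G(z)=(H-z)^{-1}$.

**Lemma 1.** *Almost surely, $H$ is essentially self-adjoint on finitely supported vectors.*

*Proof.* The columns of $H$ lie in $\ell^2$ almost surely. Let $\Pi$ be the projection onto the closure of the image of the finitely supported vectors under $H+i$. For a cube $\Lambda$, the operator $A=(H+i)|_{\ell^2(\Lambda)}$ satisfies $A^*A\ge1$. So the projection $A(A^*A)^{-1}A^*$ has rank $|\Lambda|$ and is dominated by both $\Pi$ and $AA^*$. Hence
$$\operatorname{tr}1_\Lambda\Pi\ge|\Lambda|-\|1_{\Lambda^c}H1_\Lambda\|_2^2 .$$
The last term has expectation $o(|\Lambda|)$. By stationarity $\mathbb E\Pi_{xx}=1$, so $\Pi=1$ almost surely. The same argument applies to $H-i$. ∎

We use three published facts.

**(F1)** [SW] Let $A$ be self-adjoint and $\varphi$ a unit vector. Let $\mu_v$ be the spectral measure of $A+v\varphi\varphi^*$ at $\varphi$. Then $\int\mu_v(S)\,dv=|S|$ for Borel sets $S$. If $\int(\lambda-E)^{-2}d\mu_0(\lambda)<\infty$ for almost every $E$, then $\mu_v$ is pure point for almost every $v$.

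**(F2)** [Mi] If $V_0$ has a density bounded by $D$, then for $x\ne y$ and $\operatorname{Im}z>0$,
$$\mathbb E\big[\operatorname{Im}G_{xx}\operatorname{Im}G_{yy}-(\operatorname{Im}G_{xy})^2\big]\le\pi^2D^2 .$$
This holds conditionally on all entries other than $V_x,V_y$.

**(F3)** [Nu, §1.3] Let $Z$ be a finite-dimensional standard Gaussian vector. Let $F$ be a smooth bounded vector field with bounded first derivatives, and put $\delta(F)=\sum_a(Z_a-\partial_a)F_a$. Then
$$\mathbb E|\delta(F)|^2=\mathbb E\sum_a|F_a|^2+\mathbb E\sum_{a,b}\partial_bF_a\,\overline{\partial_aF_b}.$$

## 3. Proof of Theorem A

We first show that joining two intervals costs a random factor whose tails do not depend on their lengths. A resampling argument then shows that transmission through a long interval tends to zero. A multiscale iteration, in the spirit of [FS], turns this into power decay.

### 3.1 A priori bounds

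Fix $\epsilon\in(0,1)$ so small that $\alpha\ge1+3\epsilon$ and (M) holds with $\beta=\frac12+\epsilon$. For $c\in\mathbb Z$, define the distance to the cut $c$ by $\rho_c(x)=c-x$ for $x<c$ and $\rho_c(x)=x-c+1$ for $x\ge c$. Define $B_c:\ell^2(\mathbb Z)\to\ell^2(\mathbb Z)\oplus\mathcal K$ by
$$B_c\delta_x=\begin{cases}(\rho_c(x)^{-\beta}\delta_x,\ p_{\rho_c(x)}),&x<c,\\ (\rho_c(x)^{-\beta}\delta_x,\ q_{\rho_c(x)}),&x\ge c.\end{cases}$$
Then
$$\|B_c\delta_x\|\le C\rho_c(x)^{-\beta},\qquad\|B_c\|_2\le C,\qquad\|B_c1_{\{\rho_c>R\}}\|_2\le CR^{-\epsilon}.\tag{1}$$

For a finite interval $I$, let $H_I$ be the restriction of $H$ to $I$. Let $G_I=(H_I-E-i\eta)^{-1}$, extended by zero, where $\eta\ge0$. Choose $E$ uniformly from an arbitrary fixed unit interval, independently of $H$, and call the joint law $\mathbb Q$.

For nonnegative random variables, write $F\preceq F'$ if
$$\mathbb Q(F>uF')\le Cu^{-\delta}\qquad\text{for all }u\ge1 .$$
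Here $C,\delta>0$ must not depend on $\eta$, on the intervals, or on the deterministic operators $X,Y$ below. The relation is transitive and is preserved by sums and products of boundedly many terms. By Fatou's lemma it passes to almost sure limits.

The next lemma is a version of a classical weak-$L^1$ bound; compare [AENSS, Lemma 3.1] and its use in [JS1].

**Lemma 2.** *Let $A$ be self-adjoint, let $B$ have finite rank, and put $\Phi(z)=B(A-z)^{-1}B^*$. For $\eta,u>0$,*
$$\int\operatorname{tr}\log\big(1+u^{-2}|\Phi(E+i\eta)|^2\big)\,dE\le2\pi\|B\|_2^2/u .$$
*The same bound holds for the boundary values at $\eta=0$.*

*Proof.* By scaling, take $u=1$. Since $\operatorname{Im}\Phi\ge0$, we have $|1-i\Phi|^2\ge1+|\Phi|^2$. So $h=\log|\det(1-i\Phi)|$ is nonnegative and harmonic in the upper half-plane, and $2h$ dominates the integrand. The Poisson representation gives
$$\frac1\pi\int\frac{y\,h(E+i\eta)}{E^2+y^2}\,dE\le h(iy+i\eta)\le\|\Phi(iy+i\eta)\|_1\le\frac{\|B\|_2^2}y .$$
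Multiply by $y$ and let $y\to\infty$. Fatou's lemma gives the case $\eta=0$. ∎

**Lemma 3.** *Let $G$ be $G_I$ or a direct sum of such resolvents.*

*(a) For deterministic $X,Y$, we have $\|XGY\|_2\preceq\|X\|_2\|Y\|_2$.*

*(b) If $B$ is a column of at most six operators of the form $B_c1_S$, with deterministic $c$ and $S$, then $\|BGB^*\|_1\preceq1$.*

*Proof.* For (a), apply Lemma 2 to the column with entries $X/\|X\|_2$ and $Y^*/\|Y\|_2$. Then use $\log(1+\sum t_i)\le\sum\log(1+t_i)$.

For (b), let $\mathrm{sv}_n$ denote the $n$th singular value. By (1), for each $n$ there is $B'$ with $\operatorname{rank}(B-B')\le n$ and $\|B'\|_2\le Cn^{-\epsilon}$. Then $\mathrm{sv}_{3n}(BGB^*)\le\mathrm{sv}_n(B'GB'^*)$. By Lemma 2, this exceeds $un^{-1-\epsilon}$ with probability at most $Cn^{-\epsilon}/u$. Take a union over $n=1,2,4,\dots$, and bound the first two singular values by (a). Outside probability $C/u$, the trace norm is at most $Cu$. ∎

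### 3.2 The Wronskian across a cut

If $I$ is split at $c$ into $I_1\ni x$ and $I_2\ni y$, the resolvent identity reads
$$G_I(x,y)=-\Omega_c(G_{I_1}\delta_x,\,G_I\delta_y).$$
The next lemma bounds this form uniformly in the lengths of the intervals.

**Lemma 4.** *Split a finite interval $I$ into two or three consecutive intervals $I_j$. Put $G=G_I$ and $G^\circ=\bigoplus_jG_{I_j}$. Let $B$ be the column of all operators $B_c1_{I_j}$, where $c$ runs over the division points. For deterministic bounded $X,Y$,*
$$\|X(G-G^\circ)Y\|_2\preceq\|XG^\circ B^*\|_2\,\|BG^\circ Y\|_2,\tag{2}$$
$$\|XG^\circ B^*\|_2\preceq\|XGB^*\|_2 .\tag{3}$$

*Proof.* For $j<j'$, let $c$ be the cut at the right end of $I_j$. By (M),
$$1_{I_j}H1_{I_{j'}}=(B_c1_{I_j})^*(W\oplus1)(B_c1_{I_{j'}}),$$
where, for $x\in I_j$ and $y\in I_{j'}$,
$$W_{xy}=\rho_c(x)^\beta\rho_c(y)^\beta\,(H_{xy}-a(y-x)).$$
The $W_{xy}$ are centered, independent of each other and of $G^\circ$. Their variances are at most $C|x-y|^{4\beta-2\alpha}\le C|x-y|^{-2\epsilon}$. Thus $H_I=\bigoplus H_{I_j}+B^*JB$, where $J$ is a deterministic operator of bounded norm plus a finite symmetric matrix with entries $W_{xy}$.

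Fix $u\ge2$ and put $R=u^{2/\epsilon}$. Write $J=J'+J''$, where $J''$ contains the $W_{xy}$ with $|x-y|>R$. Only $O(R^2)$ bonds of length at most $R$ cross the cuts, so $\mathbb E\|J'\|^2\le CR^2$. By orthogonality of the $W_{xy}$, for fixed $P,Q$,
$$\mathbb E\|PJ''Q\|_2^2\le Cu^{-4}\|P\|_2^2\|Q\|_2^2 .\tag{4}$$

Put $\mathcal X=XG^\circ B^*$, $\mathcal Y=BG^\circ Y$ and $\mathcal G=BG^\circ B^*$. Write $\mathcal X=\|\mathcal X\|_2P_0$ and $\mathcal Y=\|\mathcal Y\|_2Q_0$. When $\|\mathcal G\|_1\le u$, polar decomposition gives $\mathcal G=uQ_1P_1$. We can choose all $P_i,Q_j$ to be functions of $G^\circ$ with Hilbert–Schmidt norm at most one.

Use the bounds in the proof of Lemma 3, and apply (4) conditionally on $G^\circ$. Outside an event of probability $C/u$,
$$\|\mathcal G\|_1\le u,\quad\|BGB^*\|\le u,\quad\|J'\|\le uR,\quad\|P_iJ''Q_j\|_2\le\frac1{4u}\ \ (i,j\in\{0,1\}).$$
Assume these bounds.

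*Adding the long bonds.* The operator
$$\mathcal T=J''(1+\mathcal GJ'')^{-1}=J''-uJ''Q_1(1+uP_1J''Q_1)^{-1}P_1J''$$
exists and satisfies $\|P_i\mathcal TQ_j\|_2\le1/(3u)$. The resolvent of $\bigoplus H_{I_j}+B^*J''B$ is $G'=G^\circ-G^\circ B^*\mathcal TBG^\circ$. Therefore
$$\|X(G'-G^\circ)Y\|_2\le\|\mathcal X\|_2\|\mathcal Y\|_2,\qquad\|BG'B^*\|\le2u,$$
$$\|XG'B^*-\mathcal X\|_2\le\tfrac13\|\mathcal X\|_2,\qquad\|BG'Y-\mathcal Y\|_2\le\tfrac13\|\mathcal Y\|_2 .$$

*Adding the rest.* The resolvent identities
$$G-G'=-G'B^*(J'-J'BGB^*J')BG',\qquad G'=G+GB^*J'BG'$$
give
$$\|X(G-G')Y\|_2\le Cu^3R^2\|\mathcal X\|_2\|\mathcal Y\|_2,\qquad\|XG'B^*\|_2\le(1+2u^2R)\|XGB^*\|_2 .$$
All losses are fixed powers of $u$. This proves (2) and (3). ∎

### 3.3 Transmission tends to zero

For $I=[b,c)$, define the transmission $\tau(I)=\|B_bG_IB_c^*\|_2$. Put $\tau_L=\tau([0,L))$. From now on $\eta=0$ unless stated otherwise.

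**Lemma 5.** *$\tau_L\to0$ in $\mathbb Q$-probability.*

*Proof.* The coupling between the two half-lines is almost surely Hilbert–Schmidt. So the restriction of $H$ to $[0,\infty)$ is essentially self-adjoint. Let $G^+_{xy}=G^+_{yx}$ be the boundary values of its Green function at $E+i0$.

We claim that, for fixed $x$, $G^+_{xy}\to0$ in probability as $y\to\infty$. Replace $V_y$ by an independent copy $V_y+\Delta$, and let $F^{(y)}$ be the resulting value of $F=G^+_{xx}$. Like every measurable function of $E$ and the entries, $F$ can be approximated in probability by functions of $E$ and finitely many entries. Resampling preserves the law, so $F-F^{(y)}\to0$ in probability.

The rank-one resolvent formula gives
$$\Delta\,(G^+_{xy})^2=(F-F^{(y)})(1+\Delta G^+_{yy}).$$
Since $V_0$ is nonconstant, there is $c>0$ such that $|\Delta|\ge c$ with conditional probability at least $c$, whatever $H$ is. Hence, for $t>0$,
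$$c\,\mathbb Q(|G^+_{xy}|^2>t)\le\mathbb Q\big(|F-F^{(y)}|\,(c^{-1}+|G^+_{yy}|)>t\big).$$
The variables $G^+_{yy}$ are tight by Lemma 2, so the right side tends to zero. This proves the claim.

Now take $\eta>0$ and $L>2R$. Apply (3) to $I=[0,N)$ split at $L$, with $X=B_01_{[0,L)}$. Truncate $B_0$ and $B_L$ at distance $R$ from their cuts, using (1) and Lemma 3(a). This gives
$$\tau_L\preceq R^{-\epsilon}+\sum_{0\le x<R}\ \sum_{|y-L|\le R}|G_{[0,N)}(x,y)| ,$$
uniformly in $R$. Let $N\to\infty$, using strong resolvent convergence, and then let $\eta\to0$. The same bound then holds at $\eta=0$ with $G^+_{xy}$ in the sum. Let $L\to\infty$, and then $R\to\infty$. ∎

### 3.4 Power decay

Put $\bar\tau=\min(1,\tau)$.

**Lemma 6.** *There is $\theta\in(0,1]$ such that $f_k(E)=\mathbb E\,\bar\tau_{2^k}^{\,\theta}$ is $O(2^{-k\epsilon\theta/2})$ for almost every $E$.*

*Proof.* Let $L=2^k$, $I_1=[0,L)$ and $I_2=[L,2L)$. Apply (2) with $X=B_01_{I_1}$ and $Y=1_{I_2}B_{2L}^*$, noting that $XG^\circ Y=0$. The remaining parts of $B_0G_{[0,2L)}B_{2L}^*$ are $\preceq L^{-\epsilon}$ by (1) and Lemma 3(a). Also $\tau\preceq1$, so $\tau\preceq\bar\tau$. Thus
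$$Z:=\frac{\bar\tau_{2L}}{\bar\tau(I_1)\bar\tau(I_2)+L^{-\epsilon}}\preceq1 .$$

Choose $\theta$ so that the $\mathbb Q$-expectation of $Z^{4\theta}$ is bounded uniformly in $k$. Put $\kappa=\epsilon\theta$ and $C_k(E)=(\mathbb EZ^{4\theta})^{1/4}$. At fixed $E$, the variables $\tau(I_1)$ and $\tau(I_2)$ are independent and identically distributed. Hölder's inequality gives
$$f_{k+1}\le C_k\,(f_k^{3/2}+2^{-k\kappa}),\qquad\int C_k(E)\,dE\le C .\tag{5}$$

Given $M\ge1$, put $h=(4M)^{-2}$. By Lemma 5, choose $k_0$ so that $M2^{-k_0\kappa}\le h/4$ and so that $f_{k_0}\le h$ outside a set of energies of measure $1/M$. Outside a further set of measure $C/M$, we have $C_{k_0+j}\le M2^{j\kappa/4}$ for all $j\ge0$.

For the remaining energies, $f_{k_0+j}\le h2^{-j\kappa/2}$ by induction. Indeed, (5) gives
$$f_{k_0+j+1}\le M2^{-j\kappa/2}(h^{3/2}+2^{-k_0\kappa})\le\tfrac12h2^{-j\kappa/2}.$$
Let $M\to\infty$. ∎

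### 3.5 Conclusion

Put $\Lambda_k=[-2^k,2^k)$ and $G_k=G_{\Lambda_k}$. Let $I_k^\pm$ be the two components of $\Lambda_{k+1}\setminus\Lambda_k$. By Lemma 6, Markov's inequality and Borel–Cantelli, $\mathbb Q$-almost surely
$$\tau(I_k^\pm)\le2^{-k\epsilon/4}\quad\text{for all large }k.\tag{6}$$

Let $D_k$ be the column with entries $B_{-2^k}$ and $B_{2^k}$, and put $t_k=2^{k/2}\|\delta_0^*G_kD_k^*\|$. Apply (2) with $X=\delta_0^*$ to the splitting $\Lambda_{j+1}=I_j^-\cup\Lambda_j\cup I_j^+$, and then apply Lemma 3(a):
$$\|\delta_0^*(G_{j+1}-G_j)Y\|\preceq2^{-j/2}t_j\|BG^\circ Y\|_2\preceq2^{-j/2}t_j\|1_{\Lambda_{j+1}}Y\|_2 .\tag{7}$$

Take $Y=D_{k+1}^*$. For $j<k$, the right side of (7) is at most $C2^{-k\beta}t_j$ by (1). For $j=k$ we use the middle expression and the bound
$$\|BG^\circ D_{k+1}^*\|_2\preceq\tau(I_k^-)+\tau(I_k^+)+2^{-k\epsilon}.$$
This holds because every block other than the two transmissions contains some $B_c$ restricted to distance at least $2^k$ from its cut. Also $\|\delta_0^*G_0D_{k+1}^*\|\preceq2^{-k\beta}$.

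For each $k$ we have used $O(k)$ relations $\preceq$. By Borel–Cantelli, for large $k$ they all hold as ordinary inequalities with a factor $k^{C}$. Sum over $j\le k$, multiply by $2^{(k+1)/2}$, and use (6):
$$t_{k+1}\le Ck^C2^{-k\epsilon/4}\Big(1+\sum_{j\le k}t_j\Big).$$
The coefficients are summable. So $\sum t_j<\infty$, and hence $t_k$ decays exponentially in $k$.

Next take $Y=1$ in (7). It gives $\|(G_{k+1}-G_k)\delta_0\|\le k^Ct_k$ for large $k$. So $G_k\delta_0$ converges in $\ell^2$ to a vector $\phi$. The rows of $H$ lie in $\ell^2$, so $(H-E)\phi=\delta_0$ entrywise. By Lemma 1, $\phi$ lies in the domain of $H$.

By stationarity and Fubini, almost surely $\delta_x\in\operatorname{Ran}(H-E)$ for all $x$ and almost every $E$. For these $E$, the spectral measure $\mu_x$ at $\delta_x$ satisfies $\int(\lambda-E)^{-2}d\mu_x<\infty$. Hence $\operatorname{Im}G_{xx}(E+i0)=0$ almost everywhere, and there is no absolutely continuous spectrum.

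If $V_0$ has a density, condition on all entries except $V_x$ and apply (F1). Every $\mu_x$ is then almost surely pure point. ∎

## 4. Proof of Theorem B

Let $g$ be the Hilbert–Schmidt norm of the Green function compressed to a cube, and let $\gamma$ be the imaginary part of its trace. At fixed $\operatorname{Im}z>0$, the ratio $g/\gamma$ is small on very large cubes. We show that smallness passes down to cubes of a fixed size, with losses independent of $z$.

As in [vSW], a Gaussian component of $H$ acts by shifting the spectral parameter into the upper half-plane. Here the shift is kept random, so we need neither concentration nor regularity of the density of states.

### 4.1 A Gaussian estimate

Let $\Lambda$ be a finite set. Let $Z_{ij}$, for $i\ne j$ in $\Lambda$, be independent standard Gaussians, and put $\partial_{ij}=\partial/\partial Z_{ij}$. Set $Z_{ii}=0$ and $\partial_{ii}=0$. Write $\|\nabla U\|^2=\sum_{i,j}\|\partial_{ij}U\|_2^2$.

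**Lemma 7.** *Let $U(Z)$ be a smooth bounded matrix function with bounded first derivatives. Put $Y_{iy}=\sum_j(Z_{ij}-\partial_{ij})U_{jy}$. For a deterministic matrix $T$, both $\mathbb E\|TY\|_2^2$ and $\mathbb E|\operatorname{tr}TY|^2$ are at most*
$$\|T\|_2^2\,\mathbb E\|U\|_2^2+\|T\|^2\,\mathbb E\|\nabla U\|^2 .$$

*Proof.* Apply (F3) to $F_{ij}=T_{xi}U_{jy}$, $i\neq j$, and sum over $x,y$. The first term contributes at most $\|T\|_2^2\,\mathbb E\|U\|_2^2$. With $w_{xyjj'}=\sum_i\overline{T_{xi}}\,\partial_{ij}U_{j'y}$, the second term is
$$\mathbb E\sum w_{xyj'j}\overline{w_{xyjj'}}\le\mathbb E\sum|w_{xyjj'}|^2\le\|T\|^2\,\mathbb E\|\nabla U\|^2 .$$
For the trace, apply (F3) and Cauchy–Schwarz to $F_{ij}=(UT)_{ji}$. ∎

### 4.2 One change of scale

Let $A$ be a deterministic complex symmetric matrix on $\mathbb C^\Lambda$ with negative definite imaginary part, and let $\sigma>0$. In this subsection put
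$$K=\sigma(Z+Z^{\mathsf T}),\quad G=(A+K)^{-1},\quad g=\|G\|_2,\quad\gamma=\operatorname{Im}\operatorname{tr}G>0,\quad\omega=2\sigma^2\operatorname{tr}G .$$
For $\operatorname{Im}\zeta>0$ let $M(\zeta)=(A-\zeta)^{-1}$, so that $\|M(\zeta)\|\le1/\operatorname{Im}\zeta$. Put $M=M(\omega)$. Given coordinate projections $P_1,\dots,P_n$ with sum $1$, define
$$\mathcal R=|\operatorname{tr}(G-M)|+\sum_i\|P_i(G-M)P_i\|_2 .$$

**Proposition 8.** *If $\mathcal R<\gamma$, then $\|M\|_2\le1/\sigma$. For $0<\kappa\le n^{-1/2}$,*
$$\mathbb E\big[\min(\mathcal R,\gamma);\ g\le\kappa\gamma\big]\le C\kappa\,\mathbb E\gamma,$$
*where $C$ is an absolute constant.*

*Proof.* **Step 1: reduction.** Put $p(\zeta)=1+\sigma\|M(\zeta)\|_2$. Since $\operatorname{Im}M\ge(\operatorname{Im}\omega)MM^*$,
$$2\sigma^2\gamma\|M\|_2^2\le\operatorname{Im}\operatorname{tr}M\le\gamma+\mathcal R .$$
This gives the first assertion. If $p(\omega)>2$, it also gives $\mathcal R/\gamma\ge2(p(\omega)-1)^2-1\ge p(\omega)/2$. So in all cases
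$$\min(\mathcal R,\gamma)\le2\mathcal R/p(\omega).$$

**Step 2: freezing the shift.** With $D=(K+\omega)G$ we have $G-M=-MD$. The function
$$\mathcal R(\zeta)=|\operatorname{tr}M(\zeta)D|+\sum_i\|P_iM(\zeta)DP_i\|_2$$
is subharmonic in $\zeta$, and $\mathcal R(\omega)=\mathcal R$. Average it over the disc $|\zeta-\omega|\le\frac15\operatorname{Im}\omega$. On this disc $|\zeta-\omega|\le\frac14\operatorname{Im}\zeta$, and the resolvent identity gives $p(\zeta)\le\frac54p(\omega)$. Hence
$$\min(\mathcal R,\gamma)\le C\int1\{|\zeta-\omega|\le\tfrac14\operatorname{Im}\zeta\}\,\frac{\mathcal R(\zeta)}{p(\zeta)}\,\frac{d^2\zeta}{(\operatorname{Im}\zeta)^2}.\tag{8}$$

**Step 3: a cutoff.** Fix $\zeta$ and put $h=\kappa\operatorname{Im}\zeta/(2\sigma^2)$. Take a smooth function $0\le\chi\le1$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set
$$\psi=\chi\big(4|\omega-\zeta|/\operatorname{Im}\zeta\big)\,\chi\big(g/(2h)\big).$$
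Then $\psi=1$ whenever $g\le\kappa\gamma$ and $|\zeta-\omega|\le\frac14\operatorname{Im}\zeta$. It vanishes outside the event
$$S_\zeta=\{|\omega-\zeta|\le\tfrac12\operatorname{Im}\zeta,\ g\le4h\}.$$

Let $Q$ be a coordinate projection. From $\partial_{ij}G=-\sigma G(e_ie_j^{\mathsf T}+e_je_i^{\mathsf T})G$ for $i\ne j$, we get
$$\|\nabla(GQ)\|\le2\sigma g\|GQ\|_2,\qquad\|\nabla g\|\le2\sigma g^2,\qquad\|\nabla\operatorname{tr}G\|\le2\sigma g^2 .$$
Since $\kappa\le1$, it follows that
$$\|\nabla\psi\|\le C\sigma h1_{S_\zeta},\qquad\|\nabla(\psi GQ)\|\le C\sigma h\|GQ\|_21_{S_\zeta}.\tag{9}$$

**Step 4: integration by parts.** Let $Y$ be as in Lemma 7 with $U=\psi GQ$. Define $Y'$ in the same way with $Z_{ji},\partial_{ji}$ in place of $Z_{ij},\partial_{ij}$. Since $U$ depends only on $K$, the matrices $Y$ and $Y'$ have the same law. We have
$$\sum_j\partial_{ij}G_{jy}=-\sigma\big[(\operatorname{tr}G)G+G^2-2\operatorname{diag}(G)\,G\big]_{iy}.$$
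Regard $\nabla\psi$ as the matrix $(\partial_{ij}\psi)$. By the choice of $\omega$,
$$\psi DQ=\sigma(Y+Y')+FGQ,\qquad F=2\sigma\nabla\psi-2\sigma^2\psi\,(G-2\operatorname{diag}G).$$
By (9), $\|F\|_2\le C\sigma^2h1_{S_\zeta}$.

If $T$ is deterministic and $\|T\|\le1/\operatorname{Im}\zeta$, then $\sigma^2h\|T\|\le\kappa/2$. Lemma 7 and (9) therefore give
$$\mathbb E\,\psi^2\big(\|TDQ\|_2^2+|\operatorname{tr}TDQ|^2\big)\le C(\sigma^2\|T\|_2^2+\kappa^2)\,\mathbb E\big[\|GQ\|_2^2;S_\zeta\big].$$
Use this with $(T,Q)=(P_iM(\zeta),P_i)$ and with $(T,Q)=(M(\zeta),1)$. Apply Cauchy–Schwarz in the expectation and then in $i$. Since $n\kappa^2\le1$,
$$\mathbb E\,\psi\mathcal R(\zeta)\le C\,\mathbb P(S_\zeta)^{1/2}\big(\sigma^2\|M(\zeta)\|_2^2+n\kappa^2\big)^{1/2}\,\mathbb E[g^2;S_\zeta]^{1/2}\le Cp(\zeta)\,h\,\mathbb P(S_\zeta).$$

**Step 5: integration in $\zeta$.** Take the expectation of (8) on $\{g\le\kappa\gamma\}$ and insert the last bound. On $S_\zeta$ we have $h\le2\kappa\gamma$. For each $\omega$, the set $\{\zeta:|\omega-\zeta|\le\frac12\operatorname{Im}\zeta\}$ has the same finite hyperbolic area. By Fubini the result is at most $C\kappa\,\mathbb E\gamma$. ∎

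### 4.3 Iteration

Square summability of $s$ forces $\alpha>d/2$. So $\epsilon=\frac12(1-\alpha/d)$ lies in $(0,\frac14)$. A cube of level $k$ has side $2^{k^2}$ and volume $N_k=2^{dk^2}$. Put
$$n_k=N_{k+1}/N_k,\qquad\kappa_k=N_k^{-\epsilon},\qquad\sigma_k=c_0N_k^{-\alpha/d}.$$
Choose $c_0>0$ so that $2\sigma_k^2\le s(x-y)^2$ for distinct points of any cube of level $k$. For large $k$ we have $\kappa_{k+1}\le n_k^{-1/2}$.

Fix $z=E+i\eta$ with $\eta>0$. For a cube $\Lambda$ of level $k$, let $G^\Lambda=1_\Lambda G(z)1_\Lambda$, $g_\Lambda=\|G^\Lambda\|_2$ and $\gamma_\Lambda=\operatorname{Im}\operatorname{tr}G^\Lambda$.

In law, $H=H'+K$, where $K$ is the matrix of §4.2 on $\Lambda$ with $\sigma=\sigma_k$, and $H'$ is independent of $K$. Then $G^\Lambda=(A+K)^{-1}$, where $A$ is the inverse of the compression of $(H'-z)^{-1}$ to $\Lambda$. So Proposition 8 applies conditionally on $H'$.

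Put $\Gamma=\operatorname{Im}G_{00}(z)$ and $m=\mathbb E\Gamma$. For $\Lambda$ of level $k$, define
$$b_k=N_k^{-1}\,\mathbb E[\gamma_\Lambda;\ g_\Lambda>\kappa_k\gamma_\Lambda].$$
Since $\eta\,G^*G=\operatorname{Im}G$, we have $g_\Lambda^2\le\gamma_\Lambda/\eta$. So $g_\Lambda>\kappa_k\gamma_\Lambda$ implies $\gamma_\Lambda<1/(\eta\kappa_k^2)$. Hence $b_k\to0$ at fixed $z$.

Divide a cube $\Lambda$ of level $k+1$ into $n_k$ cubes $\Lambda_i$ of level $k$. Then
$$\sum_i\gamma_{\Lambda_i}1\{g_{\Lambda_i}>\kappa_k\gamma_{\Lambda_i}\}\le\min\Big(\gamma_\Lambda,\ \frac1{\kappa_k}\sum_ig_{\Lambda_i}\Big)\le\frac{\min(\mathcal R,\gamma_\Lambda)+\sqrt{n_k}/\sigma_{k+1}}{\kappa_k}.$$
The last inequality is clear if $\mathcal R\ge\gamma_\Lambda$. Otherwise it follows from $\sum_ig_{\Lambda_i}\le\mathcal R+\sqrt{n_k}\|M\|_2$ and the first assertion of Proposition 8.

Use this bound on $\{g_\Lambda\le\kappa_{k+1}\gamma_\Lambda\}$, and the bound $\gamma_\Lambda$ on the complement. For large $k$, Proposition 8 gives
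$$b_k\le b_{k+1}+Cn_k^{-\epsilon}m+C\sqrt{n_k}\,N_{k+1}^{-\epsilon}.$$
Both error sequences are summable. Therefore
$$b_k\le\varepsilon_k(1+m),\tag{10}$$
where $\varepsilon_k\to0$ and $\varepsilon_k$ does not depend on $z$.

Now apply Proposition 8 to a cube of level $k$ with $n=1$. Put $u_k=\sqrt{N_k}/\sigma_k$. If $\gamma_\Lambda>u_k$, then $|\operatorname{tr}M|\le N_k/(2\sigma_k^2\gamma_\Lambda)\le\gamma_\Lambda/2$, and so $\mathcal R\ge\gamma_\Lambda/2$. By stationarity and (10),
$$\mathbb E[\Gamma;\Gamma>u_k]\le N_k^{-1}\,\mathbb E[\gamma_\Lambda;\gamma_\Lambda>u_k]\le(\varepsilon_k+C\kappa_k)(1+m).$$
For one large $k$ this gives $m\le u_k+\frac12(1+m)$, so $m$ is bounded uniformly in $z$. Letting $k\to\infty$ then shows that the family $\{\operatorname{Im}G_{00}(z):\operatorname{Im}z>0\}$ is uniformly integrable.

Let $\mu$ be the spectral measure at $\delta_0$, and let $I$ be a bounded open interval. By Fatou's lemma and uniform integrability,
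$$\mathbb E\mu(I)\le\liminf_{\eta\to0}\frac1\pi\,\mathbb E\!\int_I\operatorname{Im}G_{00}(E+i\eta)\,dE=\frac1\pi\,\mathbb E\!\int_I\operatorname{Im}G_{00}(E+i0)\,dE=\mathbb E\mu_{\rm ac}(I).$$
So $\mu$ is almost surely absolutely continuous. By stationarity, the same holds at every site. ∎

## 5. Proof of Theorem C

The proof makes resonance counting rigorous; compare [AW].

Let $\mu$ be the spectral measure at $\delta_0$. By (F1), $\mathbb E\mu$ is absolutely continuous. So $\mu$ is almost surely carried by the set $S$ of energies at which $\mathbb E\operatorname{Im}G_{00}(E+i\eta)$ has a finite positive limit $\ell(E)$ as $\eta\to0$. Fix $E\in S$.

**Step 1: resonances occur at infinitely many scales.** Let $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$ and $\eta=20/(\ell(E)|\Lambda_L|)$. Put
$$A_L=\eta\,1_{\Lambda_L}\operatorname{Im}G(E+i\eta)1_{\Lambda_L},\qquad Y_L=\operatorname{tr}A_L=\eta^2\|G(E+i\eta)1_{\Lambda_L}\|_2^2 .$$
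Then $0\le A_L\le1$ and $\mathbb EY_L\to20$. Summing (F2) over pairs of sites gives
$$\mathbb EY_L^2\le\mathbb E\operatorname{tr}A_L^2+C\eta^2|\Lambda_L|^2\le C(E).$$
By the Paley–Zygmund inequality, $\limsup Y_L\ge9$ with positive probability.

This event is translation invariant. Indeed, a unit translate of $\Lambda_L$ lies in $\Lambda_{L+1}$. Moreover, replacing $L$ by $L+1$ changes $\eta^2/((\lambda-E)^2+\eta^2)$ by a factor that tends to one uniformly in $\lambda$. By ergodicity, $\limsup Y_L\ge9$ almost surely.

**Step 2: removing the origin.** Let $H^0$ be $H$ with the site $0$ removed, and let $G^0$ be its resolvent, extended by zero. By the Schur complement formula, $G-G^0$ has rank one. Its norm is at most $2/\eta$. Hence $\limsup\eta\|G^01_{\Lambda_L}\|_2\ge1$.

Put $w_x=\sup_{\eta>0}\|G^0(E+i\eta)\delta_x\|^2$. Then $L^{-2d}\sum_{x\in\Lambda_L}w_x$ does not tend to zero. By dominated convergence this forces $\sum_{x\neq0}|x|^{-2d}w_x=\infty$. So almost surely
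$$\sum_{x\ne0}s(x)^2w_x=\infty .\tag{11}$$

**Step 3: the column at the origin.** Condition on $H^0$ and consider the linear space
$$\mathcal V_E=\Big\{v:\sup_{\eta>0}\|G^0(E+i\eta)v\|<\infty\Big\}.$$
We claim that $h=(H_{x0})_{x\ne0}$ almost surely does not belong to $\mathcal V_E$.

If some $\delta_x\notin\mathcal V_E$, then, given the other coordinates, at most one value of $h_x$ puts $h$ in $\mathcal V_E$. The claim follows because the law of $h_x$ is atomless.

Otherwise $\{h\in\mathcal V_E\}$ is a tail event. Suppose it has probability one, and let $h'$ be an independent copy of $h$. Then $q_\eta=\|G^0(E+i\eta)(h-h')\|^2$ is almost surely bounded in $\eta$. By (11) and monotone convergence, $\mathbb Eq_\eta\to\infty$ as $\eta\to0$. The fourth-moment hypothesis gives $\mathbb Eq_\eta^2\le C(\mathbb Eq_\eta)^2$. This contradicts the Paley–Zygmund inequality, and the claim follows.

**Step 4: conclusion.** By Fubini, the set $\mathcal N=\{E\in S:h\in\mathcal V_E\}$ almost surely has Lebesgue measure zero. It does not depend on $V_0$, so (F1) gives $\mu(\mathcal N)=0$ almost surely.

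If $E\in S$ is an atom of $\mu$, there is an eigenvector $\phi$ with $\phi_0=1$. Its restriction $\phi'$ to the other sites satisfies $(H^0-E)\phi'=-h$. Thus $E\in\mathcal N$, a contradiction. So $\mu$ has no atoms. By stationarity, $H$ has no eigenvalues. ∎

Theorems A, C and B give the three cases of the Main Theorem.
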